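\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cat}{\operatorname{cat}}
\newcommand{\Lip}{\operatorname{Lip}}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Assumption}[Theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}

\begin{document}
\title{Periodic solutions to the Wheeler--Feynman equations for every neutral system of point charges}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Wheeler--Feynman equations for $N$ point charges in $\RR^3$, which interact through the mean of their retarded and advanced Li\'enard--Wiechert fields. We prove that every electrically neutral system with $N\ge3$, whatever its masses and charges, has infinitely many periodic motions which are not rigid. More precisely, the number of geometrically distinct ones with minimal period $T$ tends to infinity with $T$. An external electric field is also allowed. The solutions are found by applying a non-smooth Lusternik--Schnirelmann principle to the Fokker action. We give applications to ions and to a hydrogen atom in an electromagnetic field which is periodic in space and time.
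\end{abstract}

\section{Introduction}

In the time-symmetric electrodynamics of Fokker \cite{Fo29} and of Wheeler and Feynman \cite{WhFe49}, $N$ point particles with masses $m_i$ and charges $q_i$ obey the system
\begin{equation}\label{eq:intro}
\frac{d}{dt}\left(\frac{m_i\dot x_i}{\sqrt{1-|\dot x_i|^2/c^2}}\right)
=\frac{q_i}{2}\sum_{j\ne i}\sum_{\sigma=\pm}\left(E_j^\sigma(t,x_i)+\dot x_i\times B_j^\sigma(t,x_i)\right),\qquad x_i\in\RR^3.
\end{equation}
Here $c$ is the speed of light, and $(E_j^-,B_j^-)$, $(E_j^+,B_j^+)$ are the retarded and advanced Li\'enard--Wiechert fields of the $j$-th particle. No charge acts on itself, so no divergence appears. On the other hand, the force depends on the positions, velocities and accelerations of the other charges at past and future times, and these times depend on the solution.

A basic question is whether this theory has bound states. Does a given system of charges, say a lithium atom or a water molecule, admit a bounded motion which is free of collisions for all times? For two opposite charges, Schild \cite{Sc63} found uniform circular motions. Deckert, D\"urr and Vona \cite{DeDuVo} describe the existence of solutions to \eqref{eq:intro} as open apart from this example, two repelling charges on a line (see \cite{Dr79,BaDeDuHi}), and a result for extended charges on bounded time intervals \cite{BaDeDu13}. Schild's orbit is also the explicit bound solution used in the recent work \cite{Kh26}. De Luca \cite{DL09,DL16} studied a variational boundary value problem for two charges, and he mentions in \cite{DL16} some circular solutions with more particles. We know of no bounded solution for $N\ge3$ in the literature other than such circular motions.

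One may try to continue periodic orbits of the Coulomb problem, obtained for $c=\infty$. Yang, Gimeno and de la Llave \cite{YaGiLl} proved a general theorem of this kind for state-dependent delays, with electrodynamics among its applications. It requires $1$ to be a simple Floquet multiplier. As they point out, this fails in the presence of a conserved quantity, and hence for every isolated system of charges.

Our starting point is instead a paper by Boscaggin, Dambrosio and Papini \cite{BoDaPa}. They consider one test particle in the Li\'enard--Wiechert field of charges whose periodic motion is \emph{prescribed}, and obtain infinitely many periodic solutions from a Lusternik--Schnirelmann principle for non-smooth functionals. We carry this idea over to \eqref{eq:intro}, where all the trajectories are unknown.

In this way we answer the above question for all neutral systems. If $N\ge3$ and
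\[
q_1+\dots+q_N=0,
\]
then for every $n$ and every sufficiently large $T$ system \eqref{eq:intro} has at least $n$ geometrically distinct solutions of minimal period $T$, none of which is rigid (cf. Theorem \ref{thm:isolated}). There is no condition on the masses and no other condition on the charges. The same holds for every positive atomic ion with at least two electrons. The statement on neutral systems follows by scaling from our main result, Theorem \ref{thm:main}, where the period is fixed, $c$ is large, and an external electric field of any size with half-wave symmetry is allowed.

These motions are slow compared with light. For a light charge attracted by a heavy one we also obtain a result with no such restriction. Given $c$, $T$ and any external electromagnetic potential which is periodic in space and $T$-periodic in time, the number of $T$-periodic solutions with distinct actions tends to infinity with the mass of the heavy charge (cf. Theorem \ref{thm:hydrogen}). Our thresholds are not explicit, and we make no claim about stability.

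All the solutions are critical points of the Fokker action, which is of class $C^1$ on loops of class $C^2$ (Lemma \ref{lem:action}). Because of the delays, the force can be controlled in a Lipschitz way only on sets where the accelerations are uniformly Lipschitz in time (Lemma \ref{lem:delay}). Working on such a set, we reduce the action to a Lipschitz function on a compact manifold and apply the non-smooth min-max principle (Lemma \ref{lem:continuation}). The manifold is a product of copies of $SO(3)$. It is built by repeatedly replacing a particle with a tight pair of opposite charges (Lemma \ref{lem:split}). A pair with zero total charge is inserted at the centre of symmetry, and this is what allows us to reach every neutral system (Lemma \ref{lem:neutral}).

Several ingredients have well-known origins. Tight pairs are the lunar orbits of celestial mechanics \cite{Cr67,Me81}. The use of the category of a manifold of periodic orbits goes back to Weinstein \cite{We78}, and antiperiodicity was used in \cite{AmCZ89} to isolate the circular Kepler orbits. The contraction in a weak norm on a set bounded in a stronger one is the technique of \cite{YaGiLl}. For Theorem \ref{thm:hydrogen} we take two more ideas from \cite{BoDaPa}: a speed limit makes the Coulomb singularity a barrier for the action, and compact sets of large category can be shrunk to fit the constraints. The removal of the constraints follows the pattern of \cite{BrMa10,ArBeTo19,Mo20}.

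Section \ref{sec2} contains the min-max principle. Section \ref{sec3} is devoted to the main theorem. Isolated systems and the forced hydrogen atom are treated in Section \ref{sec4}.

\section{An abstract result}\label{sec2}

We need a variant of the principle in \cite[Section 2]{BoDaPa} which counts the critical points between two levels. It belongs to the theory of Chang \cite{Ch81} and Szulkin \cite{Sz86}. In our situation the proof is short, so we include it.

\begin{Assumption}\label{ass}
In a Banach space $\mathcal X$, the set $K$ is closed and convex, $\Lambda$ is open, and $D=K\cap\Lambda$. Moreover:
\begin{enumerate}
\item $\Phi:\Lambda\to\RR$ is locally Lipschitz continuous;
\item $f:D\to\mathcal M$ is a continuous map into a connected Banach manifold;
\item $K$, $\Lambda$, $\Phi$ and $f$ are invariant under a discrete, possibly trivial, group $\Gamma$ of translations of $\mathcal X$.
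\end{enumerate}
\end{Assumption}

We write $\Phi^{a}=\{x\in D:\Phi(x)\le a\}$ and
\[
\Phi^\circ(x;u)=\limsup_{w\to x,\ \tau\to0^+}\frac{\Phi(w+\tau u)-\Phi(w)}{\tau}.
\]
This function is upper semicontinuous in $(x,u)$ and sublinear in $u$ \cite[Proposition 2.1.1]{Cl90}. If a segment $[x,x+u]$ lies in $\Lambda$, then $\Phi(x+u)-\Phi(x)\le\Phi^\circ(y;u)$ at some point $y$ of it \cite[Theorem 2.3.7]{Cl90}.

\begin{Definition}
A point $x\in D$ is \emph{critical} if $\Phi^\circ(x;z-x)\ge0$ for all $z\in K$. For $S\subset D$, we denote by $\cat_f(S)$ the least number of relatively open subsets of $D$ which cover $S$ and on each of which $f$ is homotopic to a constant.
\end{Definition}

\begin{Theorem}\label{thm:abstract}
Under Assumption \ref{ass}, let $a<b$. Suppose that $\cat_f(\Phi^a)$ is finite and that $\{x\in D:a-1\le\Phi(x)\le b+1\}$ is compact modulo $\Gamma$. Then there are, modulo $\Gamma$, at least $\cat_f(\Phi^b)-\cat_f(\Phi^a)$ critical points with level in $[a,b]$.
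\end{Theorem}

\begin{proof}
The set $\mathcal C$ of critical points is closed in $D$. For $x\in D\setminus\mathcal C$ there are $z_x\in K$ and $\delta_x\in(0,1)$ such that the ball $B(x,2\delta_x)$ lies in $\Lambda$, is disjoint from its translates under $\Gamma$, and
\[
\Phi^\circ(y;z_x-x')<0,\qquad\|z_x-x'\|<1,\qquad\forall\ y,x'\in B(x,2\delta_x).
\]
Take a locally finite partition of unity $\{\theta_j\}$ on $D\setminus\mathcal C$, with $\theta_j$ supported in a ball $B(x_j,\delta_{x_j})$. Take also a continuous function $\tau>0$ on $D\setminus\mathcal C$ such that $\tau\le\dist(\cdot,\mathcal C)$, and $\tau\le\delta_{x_j}$ on the support of $\theta_j$. We make all these choices on the quotient by $\Gamma$. Set
\[
\eta(x)=x+\tau(x)\sum_j\theta_j(x)(z_{x_j}-x)\quad\text{if }x\notin\mathcal C,\qquad\eta(x)=x\quad\text{if }x\in\mathcal C.
\]
The map $\eta$ is continuous and commutes with $\Gamma$. The segment $[x,\eta(x)]$ lies in $D$, so $\eta$ is homotopic to the identity. By the properties of $\Phi^\circ$ recalled above, $\Phi(\eta(x))<\Phi(x)$ for $x\notin\mathcal C$.

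We may assume that there are finitely many critical $\Gamma$-orbits with level in $[a,b]$. Let $n_s$ of them have level $s\in[a,b]$. They are covered by a union $O_s$ of $n_s$ sets, each the preimage under $f$ of a contractible open set. We claim that, for some $\delta>0$,
\[
\eta(\Phi^{s+\delta}\setminus O_s)\subset\Phi^{s-\delta}.
\]
Otherwise there are $x_k\in D\setminus O_s$ with $s-1/k<\Phi(\eta(x_k))\le\Phi(x_k)\le s+1/k$. Modulo $\Gamma$, a subsequence converges to some $x\in D\setminus O_s$ with $\Phi(\eta(x))=\Phi(x)=s$. This point is critical, against the choice of $O_s$.

Pulling back coverings through $\eta$, we get $\cat_f(\Phi^{s+\delta})\le\cat_f(\Phi^{s-\delta})+n_s$. Thus the nondecreasing function $s\mapsto\cat_f(\Phi^s)$ is locally constant at the regular levels in $[a,b]$ and jumps by at most $n_s$ at the others. The conclusion follows.
\end{proof}

\begin{Corollary}\label{cor:manifold}
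Let $Z$ be a compact connected smooth manifold without boundary and let $\varphi:Z\to\RR$ be Lipschitz continuous. Then there are at least $\cat(Z)$ points $\zeta$ such that, in a local chart, $\varphi^\circ(\zeta;u)\ge0$ for every $u$.
\end{Corollary}

\begin{proof}
Embed $Z$ in a Euclidean space $K=\mathcal X$ and let $d=\dist(\cdot,Z)$. Let $\Lambda=\{d<\delta\}$ be a tubular neighbourhood, with projection $f:\Lambda\to Z$. The function $\Phi=\varphi\circ f+d^2/(\delta^2-d^2)$ has compact sublevels. Its critical points lie on $Z$, as one sees by testing with the direction $f(x)-x$. Moreover, $\Phi^\circ(\zeta;u)\le\varphi^\circ(\zeta;u)$ for $u$ tangent to $Z$ at $\zeta$. Theorem \ref{thm:abstract} now applies with $a<\min\varphi$ and $b=\max\varphi$.
\end{proof}

\section{The main result}\label{sec3}

Let $m_i>0$ and $q_i\ne0$, in units such that $4\pi\eps_0=1$. Consider a path $x_j\in C^2(\RR;\RR^3)$ with $\|\dot x_j\|_\infty<c$, a sign $\sigma$ and a point $(t,y)$ with $y\ne x_j(t)$. By the contraction principle there is exactly one $s$ such that
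\begin{equation}\label{eq:cone}
s=t+\frac{\sigma}{c}\,|y-x_j(s)|.
\end{equation}
With $z=y-x_j(s)$, $\nn=z/|z|$ and $\beta=\dot x_j(s)/c$, the Li\'enard--Wiechert potentials are
\[
V_j^\sigma(t,y)=\frac{q_j}{(1+\sigma\nn\cdot\beta)|z|},\qquad A_j^\sigma(t,y)=\frac{\beta}{c}\,V_j^\sigma(t,y).
\]
Their fields are given by (see \cite[Chapter 14]{Ja75})
\[
E_j^\sigma=\frac{q_j}{(1+\sigma\nn\cdot\beta)^3}\left(\frac{(1-|\beta|^2)(\nn+\sigma\beta)}{|z|^2}+\frac{\nn\times((\nn+\sigma\beta)\times\ddot x_j(s))}{c^2|z|}\right)
\]
and $B_j^\sigma=-\sigma\,\nn\times E_j^\sigma/c$. We denote by $F_i[x]$ the right-hand side of \eqref{eq:intro} and set $p_i(v)=m_iv/\sqrt{1-|v|^2/c^2}$. Given external potentials $V,A$ of class $C^2$ on $\RR\times\RR^3$, $T$-periodic in time, with fields $E=-\nabla V-\partial_tA$ and $B=\operatorname{curl}A$, we study the system
\begin{equation}\label{eq:WF}
\mathcal R_i(x):=\frac{d}{dt}p_i(\dot x_i)-F_i[x]-q_i\left(E(t,x_i)+\dot x_i\times B(t,x_i)\right)=0,\qquad i=1,\dots,N.
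\end{equation}

Let $C^2_T$ be the space of $T$-periodic paths $x=(x_1,\dots,x_N)$ of class $C^2$, and put
\[
\delta(x)=\min_{i\ne j}\min_t|x_i(t)-x_j(t)|,\qquad
\Lambda=\{x\in C^2_T:\ \delta(x)>0,\ \|\dot x_i\|_\infty<c\ \ \forall\, i\}.
\]
A \emph{$T$-periodic solution} is an element of $\Lambda$ satisfying \eqref{eq:WF}. A path is \emph{rigid} if all its mutual distances are constant. Paths with different values of $\delta$ are \emph{geometrically distinct}: they are not related by isometries of space or time, nor by a relabelling of the particles.

\begin{Theorem}\label{thm:main}
Let $N\ge2$ and $T>0$, and assume that:
\begin{itemize}
\item[(Q)] $q_1+\dots+q_N=0$;
\item[(V)] $A\equiv0$, $V$ is of class $C^\infty$ and $V(t+T/2,-y)=V(t,y)$ for all $(t,y)$.
\end{itemize}
Then there are pairwise disjoint intervals $\Delta_1,\Delta_2,\ldots\subset(0,+\infty)$ and numbers $c_1,c_2,\ldots$ with the following property. For every $p\ge1$ and $c\ge c_p$, system \eqref{eq:WF} has at least $3N/2+1$ solutions of period $T$ with $\delta(x)\in\Delta_p$. If $N\ge3$, these solutions have minimal period $T$ and are not rigid.
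\end{Theorem}

\begin{Remark}
No smallness, sign or growth condition is imposed on $V$. Assumption (V) covers $V\equiv0$ and every smooth uniform field with $E(t+T/2)=-E(t)$, such as a monochromatic one with any polarization.
\end{Remark}

We begin the proof with the variational setting. Take $y=x_i(t)$ in \eqref{eq:cone}. Then
\begin{equation}\label{eq:geometry}
\dot s=\frac{1+\sigma\nn\cdot\dot x_i(t)/c}{1+\sigma\nn\cdot\dot x_j(s)/c},\qquad
|z-(x_i(t)-x_j(t))|\le\frac{\|\dot x_j\|_\infty}{c}\,|z|,
\end{equation}
and the force has the form
\begin{equation}\label{eq:force}
F_i[x](t)=\sum_{j\ne i}\sum_\sigma\frac{q_iq_j}{2}\left(\mathsf f^\sigma+\frac{1}{c^2}\,\mathsf g^\sigma\,\ddot x_j(s)\right).
\end{equation}
The vector $\mathsf f^\sigma$ and the matrix $\mathsf g^\sigma$ are evaluated at $(z,\dot x_i(t)/c,\dot x_j(s)/c)$. They are smooth on $(\RR^3\setminus\{0\})\times\RR^3\times\{|\beta|<1\}$ and homogeneous in $z$ of degrees $-2$ and $-1$. Moreover, $\mathsf f^\sigma$ is odd, $\mathsf g^\sigma$ is even and $\mathsf f^\sigma(z,0,0)=z/|z|^3$.

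The \emph{Fokker action} $I:\Lambda\to\RR$ is
\begin{align*}
I(x)={}&\sum_i\int_0^T\left[m_ic^2\Big(1-\sqrt{1-|\dot x_i|^2/c^2}\Big)+q_i\big(A(t,x_i)\cdot\dot x_i-V(t,x_i)\big)\right]dt\\
&+\sum_{i<j}W_{ij}(x),
\end{align*}
where
\begin{equation}\label{eq:W}
W_{ij}(x)=-\frac{q_iq_j}{2}\sum_\sigma\int_0^T\frac{1-\dot x_i(t)\cdot\dot x_j(s)/c^2}{(1+\sigma\nn\cdot\dot x_j(s)/c)\,|z|}\,dt.
\end{equation}
We write $\langle g,h\rangle=\int_0^Tg\cdot h\,dt$. The next lemma does not need (Q) or (V).

\begin{Lemma}\label{lem:action}
The functional $I$ is of class $C^1$ on $\Lambda$, and $dI(x)[h]=-\langle\mathcal R(x),h\rangle$.
\end{Lemma}

\begin{proof}
By \eqref{eq:geometry}, $t\mapsto s$ is an increasing diffeomorphism, and $s(t+T)=s(t)+T$. Its inverse solves \eqref{eq:cone} with $i,j$ exchanged and with the sign $-\sigma$; the corresponding unit vector is $-\nn$. Changing variable from $t$ to $s$ in \eqref{eq:W} thus gives $W_{ij}=W_{ji}$.

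For fixed $x_j$, the potentials $V_j^\sigma,A_j^\sigma$ are $T$-periodic and of class $C^1$ away from the trajectory of $x_j$, and
\[
W_{ij}(x)=\frac{q_i}{2}\sum_\sigma\int_0^T\left(A_j^\sigma(t,x_i)\cdot\dot x_i-V_j^\sigma(t,x_i)\right)dt.
\]
After an integration by parts, the G\^ateaux derivative with respect to $x_i$ is
\[
h_i\mapsto\frac{q_i}{2}\sum_\sigma\langle E_j^\sigma+\dot x_i\times B_j^\sigma,h_i\rangle.
\]
The derivative with respect to $x_j$ is obtained from $W_{ij}=W_{ji}$. Since $s$ depends continuously on $x$ and $\ddot x_j$ is uniformly continuous, each term of \eqref{eq:force} is a continuous map from $\Lambda$ into the continuous functions. So the partial derivatives are continuous and $W_{ij}$ is of class $C^1$. The other terms of $I$ are standard.
\end{proof}

From now until the end of the section we assume (V). Let $M$ be the mass matrix and set
\[
U(t,x)=-\sum_{i<j}\frac{q_iq_j}{|x_i-x_j|}-\sum_iq_iV(t,x_i),\qquad G_c(x)=M\ddot x-\nabla U(t,x)-\mathcal R(x).
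\]
We denote by $\Lip$ the Lipschitz constant with respect to time.

\begin{Lemma}\label{lem:delay}
For $L>1$, let $K_L=\{x\in C^2_T:\|x\|_{C^2}\le L,\ \Lip\ddot x\le L,\ \delta(x)\ge1/L\}$. There is $C>0$ such that, for all $c\ge2L$ and $x,x'\in K_L$,
\[
\|G_c(x)\|_\infty+\Lip G_c(x)\le\frac Cc,\qquad\|G_c(x)-G_c(x')\|_\infty\le\frac Cc\,\|x-x'\|_{C^2}.
\]
\end{Lemma}

\begin{proof}
Call an expression $u[x](t)$ \emph{tame} if it satisfies these two inequalities with a constant independent of $c$ in place of $C/c$. A smooth function of tame expressions is tame, provided that they range in a fixed compact subset of its domain.

All speeds are at most $c/2$. Hence \eqref{eq:cone} and \eqref{eq:geometry} give $0<\dot s\le3$ and $|s[x]-s[x']|\le4\|x-x'\|_\infty/c$. It follows that $x_j$, $\dot x_j$ and $\ddot x_j$, evaluated at $t+\theta(s-t)$, are tame uniformly in $\theta\in[0,1]$. The bound on $\Lip\ddot x$ is used here. In particular $z$ is tame, and
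\[
z-(x_i(t)-x_j(t))=-\frac{\sigma|z|}{c}\int_0^1\dot x_j(t+\theta(s-t))\,d\theta
\]
is $1/c$ times a tame expression. By \eqref{eq:geometry}, the segment from $z$ to $x_i(t)-x_j(t)$ stays at distance at least $1/(3L)$ from the origin. So, by the fundamental theorem of calculus, each bracket in \eqref{eq:force} differs from $\mathsf f^\sigma(x_i(t)-x_j(t),0,0)$ by $1/c$ times a tame expression. The same holds for $m_i\ddot x_i-\frac{d}{dt}p_i(\dot x_i)$, because $dp_i(v)/m_i$ is a smooth function of $v/c$ which equals the identity at $0$. The external forces cancel in $G_c$, and therefore $cG_c$ is tame.
\end{proof}

Call a function \emph{antiperiodic} if $x(t+T/2)=-x(t)$. Let $X$ and $Y$ be the spaces of antiperiodic paths of class $C^2$ and $C^0$, respectively. The second derivative is an isomorphism from $X$ onto $Y$. By (V) and the parity of $\mathsf f^\sigma$ and $\mathsf g^\sigma$, both $\mathcal R$ and $G_c$ map $X\cap\Lambda$ into $Y$.

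The following notion concerns the Coulomb system alone, and in it we allow uncharged particles. It describes a manifold of paths which solve the Coulomb system up to finitely many auxiliary forces.

\begin{Definition}\label{def:family}
Let $Z$ be a compact connected smooth manifold without boundary, of dimension $d\ge0$. A \emph{regular family over $Z$} consists of a smooth map $Z\ni\zeta\mapsto(x^\zeta,\kappa^\zeta)\in X\times\RR^d$ and of odd maps $\Theta_1^\zeta,\dots,\Theta_d^\zeta:\RR^{6N}\to\RR^{3N}$, jointly smooth in $\zeta$ and in their argument. With
\[
\mathcal F_\zeta(x,\kappa)=M\ddot x-\nabla U(t,x)-\sum_{l=1}^d\kappa_l\,\Theta_l^\zeta(x,\dot x),
\]
we require that:
\begin{itemize}
\item[(F1)] $\zeta\mapsto x^\zeta$ is injective, each $x^\zeta$ is free of collisions, and $\mathcal F_\zeta(x^\zeta,\kappa^\zeta)=0$;
\item[(F2)] $d\mathcal F_\zeta(x^\zeta,\kappa^\zeta):X\times\RR^d\to Y$ is onto for every $\zeta$;
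\item[(F3)] the linear map $T_\zeta Z\ni u\mapsto\big(\langle\Theta_l^\zeta(x^\zeta,\dot x^\zeta),\partial_ux^\zeta\rangle\big)_l\in\RR^d$ is invertible for every $\zeta$.
\end{itemize}
\end{Definition}

The operator in (F2) is Fredholm of index $d$, so (F2) says that its kernel has dimension $d$. It has a right inverse $P_\zeta$ depending smoothly on $\zeta$, obtained by gluing local right inverses with a partition of unity.

\begin{Lemma}\label{lem:continuation}
Suppose that the system has a regular family over $Z$. Then, for $c$ large, \eqref{eq:WF} has at least $\cat(Z)$ solutions in $X\cap\Lambda$, at distance $O(1/c)$ in $X$ from the set $\{x^\zeta:\zeta\in Z\}$.
\end{Lemma}

\begin{proof}
Apply the inverse function theorem to $h\mapsto\mathcal F_\zeta((x^\zeta,\kappa^\zeta)+P_\zeta h)$, $h\in Y$. Since $Z$ is compact, we find $g_0>0$ and a smooth map $(\mathsf x,\mathsf k)(\zeta,g)$, defined for $\zeta\in Z$ and $\|g\|_\infty\le g_0$, with bounded first and second derivatives, such that
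\[
\mathcal F_\zeta(\mathsf x(\zeta,g),\mathsf k(\zeta,g))=g,\qquad\mathsf x(\zeta,0)=x^\zeta.
\]
The set $\mathcal K=\{g\in Y:\|g\|_\infty\le g_0,\ \Lip g\le1\}$ is closed in $Y$. If $g_0$ is small, the differential equation above shows that $\mathsf x(Z\times\mathcal K)\subset K_L$ for some $L$. By Lemma \ref{lem:delay}, for $c$ large the map $g\mapsto G_c(\mathsf x(\zeta,g))$ is a contraction of $\mathcal K$. Its fixed point $g_c(\zeta)$ has norm $O(1/c)$ and satisfies
\[
\|g_c(\zeta)-g_c(\zeta')\|_\infty\le\frac Cc\left(\dist(\zeta,\zeta')+\|g_c(\zeta)-g_c(\zeta')\|_\infty\right).
\]
Set $(x_c,\kappa_c)(\zeta)=(\mathsf x,\mathsf k)(\zeta,g_c(\zeta))$. Then the map $\zeta\mapsto x_c(\zeta)-x^\zeta\in X$ has supremum norm and Lipschitz constant $O(1/c)$. By (F1) and (F3) the map $\zeta\mapsto x^\zeta$ is an embedding, so $x_c$ is injective for $c$ large. The fixed point equation reads
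\begin{equation}\label{eq:residual}
\mathcal R(x)=\sum_l\kappa_l\,\Theta_l^\zeta(x,\dot x),\qquad\text{where }(x,\kappa)=(x_c,\kappa_c)(\zeta).
\end{equation}

The function $\varphi=I\circ x_c$ is Lipschitz continuous on $Z$. Since $I$ is of class $C^1$, in a chart around $\zeta$ we have
\[
\varphi^\circ(\zeta;u)=\limsup_{\zeta'\to\zeta,\ \tau\to0^+}dI(x_c(\zeta))\left[\frac{x_c(\zeta'+\tau u)-x_c(\zeta')}{\tau}\right].
\]
By Lemma \ref{lem:action}, \eqref{eq:residual} and the estimates on $x_c(\zeta)-x^\zeta$, it follows that
\[
\varphi^\circ(\zeta;u)\le-\sum_l\kappa_l\,\langle\Theta_l^\zeta(x^\zeta,\dot x^\zeta),\partial_ux^\zeta\rangle+\frac Cc\,|\kappa|\,|u|.
\]
By (F3) we can choose $u$, with $|u|\le C'|\kappa|$, so that the sum equals $|\kappa|^2$. The constants do not depend on $\zeta$ or $c$. Hence, for $c$ large, $\varphi^\circ(\zeta;u)\le-|\kappa|^2/2$. At each of the points given by Corollary \ref{cor:manifold} we must then have $\kappa=0$, and $x_c(\zeta)$ solves \eqref{eq:WF}.
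\end{proof}

We now construct regular families. Consider a system with positions $y=(y_1,y_2,\dots)$, mass matrix $M_0$ and force function $U_0$, whose first particle has mass $m$ and charge $q$. To \emph{split} this particle means to replace it with two particles such that
\[
m'+m''=m,\qquad q'+q''=q,\qquad\alpha:=-q'q''>0.
\]
We describe the new system by $(y,r)$, where the new particles have positions $x'=y_1+m''r/m$ and $x''=y_1-m'r/m$. For an odd integer $k>0$ we set
\[
\mu=\frac{m'm''}{m},\qquad\Omega=\frac{2\pi k}{T},\qquad\eps=\Omega^{-1/3},\qquad\ell_0=\Big(\frac\alpha\mu\Big)^{1/3},\qquad\ell=\ell_0\eps^2.
\]
Thus $\ell$ is the radius of the circular Kepler orbits with angular velocity $\Omega$. Finally, let $\gamma(\lambda)=(\cos\lambda,\sin\lambda,0)$.

\begin{Lemma}\label{lem:split}
Suppose that the system has a regular family $(y^\zeta,\kappa^\zeta,\Theta^\zeta_l)$ over $Z$. Then, for every large odd $k$, the split system has a regular family over $Z\times SO(3)$. Its path with parameters $(\zeta,Q)$ satisfies, uniformly,
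\begin{equation}\label{eq:asymptotics}
\|y-y^\zeta\|_{C^2}=O(\eps),\qquad r(t)=\ell\,\big(Q\gamma(\Omega t)+O(\eps)\big).
\end{equation}
\end{Lemma}

\begin{proof}
\emph{Step 1: the auxiliary forces.} We use the linear coordinates $(y,r)$ and transform forces by the transposed map, so that the pairings in (F3) are unchanged. The mass matrix becomes $\operatorname{diag}(M_0,\mu)$, and
\[
U=U_0(t,y)+\frac{\alpha}{|r|}+R(t,y,r).
\]
Here $R$ is smooth for $y$ near the paths $y^\zeta$ and $r$ near $0$. It satisfies $R(t,y,0)=0$ and $R(t+T/2,-y,-r)=R(t,y,r)$. Therefore
\[
S(t,y,\rho,\eps)=\frac{R(t,y,\ell_0\eps^2\rho)}{\mu\ell_0^2\eps^2}
\]
extends smoothly to $\eps=0$, where it is linear in $\rho$.

Put $\rho=r/\ell$ and $v=\dot r/(\ell\Omega)$, and let $Q_1,Q_2,Q_3$ be the columns of $Q$. We let the old forces $\Theta_l^\zeta(y,\dot y)$ act on $y$ only. We add three odd forces acting on $r$ only, namely
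\[
\mu\ell\Omega\,(Q_1\cdot\rho)\,\rho\times v,\qquad\mu\ell\Omega\,(Q_2\cdot\rho)\,\rho\times v,\qquad\mu\ell\,v,
\]
with multipliers $\chi_1,\chi_2,\chi_3$. Writing $\tau=(\chi_1Q_1+\chi_2Q_2)\cdot\rho$, the equation $\mathcal F_{(\zeta,Q)}=0$ becomes
\begin{gather}
M_0\ddot y=\nabla U_0(t,y)+\sum_l\kappa_l\,\Theta_l^\zeta(y,\dot y)+\mu\ell_0^2\eps^2\,\nabla_yS,\label{eq:slow}\\
\dot\rho=\eps^{-3}v,\qquad\dot v=-\eps^{-3}\frac{\rho}{|\rho|^3}+\eps\nabla_\rho S+\tau\,\rho\times v+\eps^3\chi_3v.\label{eq:fast}
\end{gather}

\emph{Step 2: removal of the singular terms.} Consider the Kepler problem $\rho'=v$, $v'=-\rho/|\rho|^3$ near the circle $\{(\gamma(\lambda),\gamma'(\lambda))\}$. Let $H$ be the energy and $\lambda$ the mean longitude. Let $\xi,\vartheta\in\RR^2$ be the first two components of the eccentricity vector and of $\rho\times v$, respectively. It is classical that $(H,\lambda,\xi,\vartheta)$ are smooth coordinates near the circle; they are equivalent to the equinoctial elements \cite{BrCe72}. Along the Kepler flow $H,\xi,\vartheta$ are constant and $\lambda'=(-2H)^{3/2}$. The point $(\gamma(\lambda),\gamma'(\lambda))$ has coordinates $(-1/2,\lambda,0,0)$. The map $(\rho,v)\mapsto(-\rho,-v)$ becomes $(H,\lambda,\xi,\vartheta)\mapsto(H,\lambda+\pi,-\xi,\vartheta)$.

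We use these coordinates for $(Q^{-1}\rho,Q^{-1}v)$, and then replace $H$ and $\lambda$ with $\nu$ and $\phi$, where
\[
H=-\tfrac12+\eps^3\nu+\eps^4S(t,y,\rho,\eps),\qquad\lambda=\Omega t+\phi.
\]
For bounded $\nu$ and small $\eps$, the first relation can be solved smoothly for $H$. Along \eqref{eq:fast} we have
\[
\dot H=\eps\,v\cdot\nabla_\rho S+\eps^3\chi_3|v|^2,\qquad
\frac{d}{dt}(\eps^4S)=\eps\,v\cdot\nabla_\rho S+\eps^4(\partial_tS+\nabla_yS\cdot\dot y).
\]
The terms of order $\eps$ cancel in the difference, and \eqref{eq:fast} turns into
\begin{equation}\label{eq:elements}
\begin{aligned}
\dot\vartheta&=\tau\,\Xi_1+O(\eps),&\qquad\dot\xi&=\tau\,\Xi_2+O(\eps),\\
\dot\nu&=\chi_3|v|^2+O(\eps),&\dot\phi&=-3\nu+\tau\,\Xi_3+O(\eps).
\end{aligned}
\end{equation}
Here $\Xi_1,\Xi_2,\Xi_3$ are the derivatives of $\vartheta,\xi,\lambda$ with respect to $v$ in the direction $\rho\times v$. On the circle,
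\begin{equation}\label{eq:circle}
|v|=1,\qquad\tau=\chi_1\cos\lambda+\chi_2\sin\lambda,\qquad\Xi_1=(\sin\lambda,-\cos\lambda).
\end{equation}
The right-hand sides of \eqref{eq:slow} and \eqref{eq:elements} are smooth functions of
\[
(t,\ \Omega t+\phi,\ y,\ \dot y,\ \vartheta,\ \xi,\ \nu,\ \kappa,\ \chi,\ \zeta,\ Q,\ \eps)
\]
up to $\eps=0$, and $2\pi$-periodic in the second argument. Each $O(\eps)$ is $\eps$ times such a function.

\emph{Step 3: solving the system.} We look for $w=(y,\kappa,\vartheta,\xi,\nu,\phi,\chi)$ with $y\in C^2$ and $\xi\in C^1$ antiperiodic, and with $\vartheta,\nu,\phi\in C^1$ of period $T/2$. Since $k$ is odd, these conditions make $(\rho,v)$ antiperiodic, and each equation has the same parity as its unknown. We regard \eqref{eq:slow} and \eqref{eq:elements} as one equation $\mathcal H(w;\zeta,Q)=0$, with values in a space of continuous functions.

Let $w_0=(y^\zeta,\kappa^\zeta,0,0,0,0,0)$. Near $w_0$, the first and second derivatives of $\mathcal H$ with respect to $(w,\zeta,Q)$ are bounded uniformly in $k$, because the right-hand sides are never differentiated in time. Moreover, $\mathcal H(w_0;\zeta,Q)$ is $O(\eps)$ together with its derivatives in $(\zeta,Q)$.

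Up to $O(\eps)$, the differential $d_w\mathcal H(w_0)$ is the direct sum of the operator in (F2) for the old family and of
\[
(\vartheta,\xi,\nu,\phi,\chi)\mapsto\big(\dot\vartheta-\tau\Xi_1,\ \ \dot\xi-\tau\Xi_2,\ \ \dot\nu-\chi_3,\ \ \dot\phi+3\nu-\tau\Xi_3\big),
\]
with coefficients evaluated on the circle at $\lambda=\Omega t$. The latter operator does not depend on $(\zeta,Q)$, and it has a right inverse bounded uniformly in $k$. Indeed, by \eqref{eq:circle} the mean value of $\tau\Xi_1$ is $(\chi_2,-\chi_1)/2$. So the means of the first and third components determine $\chi$. Integration then gives $\vartheta$ with $\vartheta(0)=0$, the antiperiodic function $\xi$, and $\nu$ up to a constant. The mean of the last component fixes this constant, and a last integration gives $\phi$ with $\phi(0)=0$.

Let $P$ be the direct sum of $P_\zeta$ and this right inverse. The map $h\mapsto\mathcal H(w_0+Ph;\zeta,Q)$ has value $O(\eps)$ and differential $\mathrm{Id}+O(\eps)$ at $h=0$, and its second derivatives are uniformly bounded. By the contraction principle it has, for $k$ large, a unique small zero $h$. This zero is smooth in $(\zeta,Q)$, and it is $O(\eps)$ together with its first derivatives. Consequently,
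\begin{equation}\label{eq:close}
y=y^\zeta+O(\eps),\qquad\rho=Q\gamma(\Omega t)+O(\eps),\qquad v=Q\gamma'(\Omega t)+O(\eps),
\end{equation}
in the $C^2$ norm for $y$ and in the uniform norm for $\rho,v$. These relations can be differentiated once in $(\zeta,Q)$. In particular \eqref{eq:asymptotics} holds.

\emph{Step 4: the family is regular.} By \eqref{eq:close} there are no collisions. The map $(\zeta,Q)\mapsto(y,\rho(0),v(0))$ is $C^1$-close to the embedding $(\zeta,Q)\mapsto(y^\zeta,Q_1,Q_2)$, so it is injective. This gives (F1).

At the solution, $d_w\mathcal H$ is onto and Fredholm of index $d+3$, so its kernel has dimension $d+3$. The changes of variables identify this kernel with that of $d\mathcal F_{(\zeta,Q)}$. This gives (F2).

Finally, represent a unit tangent vector at $(\zeta,Q)$ by $(u,\omega)$, where $u\in T_\zeta Z$ and the variation of $Q$ is $Q(\omega\times\,\cdot\,)$. By \eqref{eq:close}, the corresponding variations of $y$ and $r$ are
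\[
\partial_uy^\zeta+O(\eps)\qquad\text{and}\qquad\ell\,\big(Q(\omega\times\gamma(\Omega t))+O(\eps)\big).
\]
The first $d$ pairings in (F3) are thus those of the old family, up to $O(\eps)$. The last three, divided respectively by $\mu\ell^2\Omega$, $\mu\ell^2\Omega$ and $\mu\ell^2$, are
\[
-\tfrac T2\,\omega_2+O(\eps),\qquad\tfrac T2\,\omega_1+O(\eps),\qquad T\omega_3+O(\eps).
\]
Hence (F3) holds for $k$ large.
\end{proof}

\begin{Lemma}\label{lem:neutral}
Under (Q), the system has a regular family over $SO(3)^n$, for some $n\ge N/2$, along which no particle passes through the origin. This family is obtained from a fixed regular family by Lemma \ref{lem:split}, with any large odd $k$.
\end{Lemma}

\begin{proof}
We argue by induction on $N$, regarding the empty system as having a regular family over a point. By (Q) there are two charges $q',q''$ of opposite signs. Let $m',m''$ be their masses.

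Suppose that $q'+q''\ne0$. Merging the two particles gives a neutral system of $N-1$ nonzero charges. We take its family and apply Lemma \ref{lem:split}. By \eqref{eq:asymptotics}, the origin is still avoided for $k$ large.

Suppose now that $q'+q''=0$. The other $N-2$ charges form a neutral system, whose family avoids the origin. Add an uncharged particle of mass $m=m'+m''$ resting at $y_1=0$, on which no auxiliary force acts. There are no collisions, and the new equation $m\ddot y_1=0$ is decoupled from the others. Since the second derivative is an isomorphism on antiperiodic functions, the enlarged family is regular. We split the added particle by Lemma \ref{lem:split}.

It remains to check that the two new charges miss the origin. As $S$ is linear in $\rho$ at $\eps=0$, relations \eqref{eq:slow} and \eqref{eq:close} give
\[
\ddot y_1(t)=\eps^2\big(C^\zeta(t)\,Q\gamma(\Omega t)+O(\eps)\big),
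\]
where the matrix $C^\zeta$ is bounded in $C^1$ and does not depend on $k$. Every antiperiodic function satisfies $g(t)=-\frac12\int_t^{t+T/2}\dot g$. Applying this to $\dot y_1$ and integrating the oscillating term by parts, we get $\dot y_1=O(\eps^3)$, and then $y_1=O(\eps^3)$. On the other hand $|r|=\ell_0\eps^2(1+O(\eps))$. So $x'$ and $x''$ do not vanish for $k$ large.

In both cases $n$ increases by one while $N$ increases by at most two.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take the family of Lemma \ref{lem:neutral}, choosing a large prime $k$ in the last splitting. By \eqref{eq:asymptotics}, its paths satisfy
\begin{equation}\label{eq:size}
\ell/2<\delta(x)<2\ell.
\end{equation}

Let $N\ge3$. Then the last splitting leaves some particle $y_2$ untouched. The function $D=y_1-y_2$ is antiperiodic, and $|D|$, $1/|D|$, $|\dot D|$ are bounded uniformly in $k$.

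If $T/j$ is a period of the path, then $j$ divides $k$, because the $k$-th Fourier coefficient of $r$ is not zero. The case $j=k$ is excluded for $k$ large: the oscillation of $D$ would be $O(1/k)$, while it is at least $2\min|D|$. Hence the minimal period is $T$.

Next, we have
\[
|x'-y_2|^2-|x''-y_2|^2=2\ell\,\big(Q\gamma(\Omega t)\cdot D(t)+O(\eps)\big).
\]
The antiperiodic function $Q_3\cdot D$ vanishes at some $t_0$. On the interval $[t_0,t_0+T/k]$ the bracket therefore takes values close to both $|D(t_0)|$ and $-|D(t_0)|$. Hence the path is not rigid.

These two properties and \eqref{eq:size} are open conditions in $X$, so they hold in a neighbourhood of the compact family. Since $SO(3)$ is the real projective $3$-space, the cup length of $SO(3)^n$ over $\ZZ_2$ is $3n$. Thus $\cat(SO(3)^n)\ge3n+1\ge3N/2+1$, and Lemma \ref{lem:continuation} gives this many solutions in that neighbourhood for $c$ large. To finish, choose primes $k_1<k_2<\cdots$ growing so fast that the corresponding intervals $\Delta_p=(\ell/2,2\ell)$ are pairwise disjoint.
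\end{proof}

\section{Applications}\label{sec4}

In both of our applications the speed of light is fixed. The first concerns isolated systems and follows from Section \ref{sec3} by scaling. The second uses Theorem \ref{thm:abstract} directly on the Fokker action, with no reference to the Coulomb problem.

\subsection{Isolated atoms, molecules and ions}

\begin{Theorem}\label{thm:isolated}
Let $c>0$ and $N\ge3$, and let the masses be arbitrary. Assume one of the following conditions:
\begin{itemize}
\item[(i)] $q_1+\dots+q_N=0$;
\item[(ii)] $q_2,\dots,q_N<0$ and $q_1+\dots+q_{N-1}>0$.
\end{itemize}
Then for every $n\ge1$ there is $T_n>0$ such that, for all $T\ge T_n$, system \eqref{eq:intro} has at least $n$ geometrically distinct non-rigid solutions of minimal period $T$.
\end{Theorem}

\begin{proof}
Take first $V\equiv0$ and period $1$. In case (i), Theorem \ref{thm:main} applies. In case (ii), start from a single particle which carries the total mass and charge and rests at the origin. This is a regular family over a point. Split off the charges $q_N,q_{N-1},\dots,q_2$ in turn. The remaining charge is positive at each step, so Lemma \ref{lem:split} applies, and the proof of Theorem \ref{thm:main} can be repeated without change.

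In both cases we obtain $n$ non-rigid solutions of minimal period $1$, with distinct values of $\delta$, whenever the speed of light $c'$ is at least $c^*=\max\{c_1,\dots,c_n\}$.

If $x$ solves \eqref{eq:intro} with speed of light $c'$, then $\theta^2x(t/\theta^3)$ solves it with speed of light $c'/\theta$, for every $\theta>0$. Indeed, the ratios of the velocities to the speed of light are unchanged, the delays in \eqref{eq:cone} are multiplied by $\theta^3$, and both sides of \eqref{eq:intro} are multiplied by $\theta^{-4}$. The claim follows with $\theta=T^{1/3}$, $c'=c\,\theta$ and $T_n=(c^*/c)^3$.
\end{proof}

\subsection{The forced hydrogen atom}

We now take $N=2$ and $\alpha=-q_1q_2>0$. The external field may have a magnetic part and need not have half-wave symmetry. The light particle is not required to be slow.

\begin{Theorem}\label{thm:hydrogen}
Fix $c$, $T$, $m_1$ and two charges of opposite signs. Let $V$ and $A$ be of class $C^2$, $T$-periodic in time, and periodic in space with respect to a lattice of rank three. Then for every $n\ge1$ there is $M_n>0$ such that, for $m_2\ge M_n$, system \eqref{eq:WF} has at least $n$ solutions of period $T$ with pairwise distinct actions.
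\end{Theorem}

\begin{proof}
It suffices to prove that for every large $a$ there is $b>a$ such that, for all large $m_2$, some solution satisfies $a\le I\le b$. One then uses $n$ disjoint intervals.

Let $K\subset C^2_T$ be the closed convex set defined by
\begin{gather*}
\|\dot x_1\|_\infty\le L_1,\qquad\|\ddot x_1\|_\infty\le L_2,\qquad\Lip\ddot x_1\le L_3,\\
\max\{\|\dot x_2\|_\infty,\ \|\ddot x_2\|_\infty,\ \Lip\ddot x_2\}\le m_2^{-1/2}.
\end{gather*}
The parameters $L_1\in[c/2,c)$, $L_2,L_3\ge1$ and $m_2\ge\max\{1,4/c^2\}$ will be fixed in Step 3. We use Theorem \ref{thm:abstract} with $\Phi=I$ and $D=K\cap\Lambda$. The group $\Gamma$ is the lattice, acting simultaneously on both particles. The map $f$ sends $x$ to $r=x_1-x_2$, regarded as an element of the connected space $\mathcal M$ of continuous $T$-periodic loops in $\RR^3\setminus\{0\}$.

\emph{Step 1: compactness.} On $D$ we have $|\dot x_2|\le c/2$, so \eqref{eq:geometry} gives $2|r|/3\le|z|\le2|r|$ in $W_{12}$. The kinetic terms of $I$ lie between $0$ and $(m_1c^2+1)T$, and the external terms are bounded. By \eqref{eq:W} there is then $C_0$, independent of the parameters, such that
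\begin{equation}\label{eq:bounds}
\frac\alpha6\int_0^T\frac{dt}{|r|}-C_0\le I(x)\le\frac{9\alpha}{2}\int_0^T\frac{dt}{|r|}+C_0,\qquad\forall\ x\in D.
\end{equation}
Since $|\dot r|\le2c$, the integral is at least $(2c)^{-1}\log(1+2cT/\min|r|)$. So for every $b$ there is $\delta_b>0$, independent of the parameters, such that $\min|r|>\delta_b$ on $\Phi^b$. If $a\ge C_0+2$ and $I(x)\ge a-1$, then \eqref{eq:bounds} also gives $\min|r|\le9\alpha T/2$, and hence a bound on $\|r\|_\infty$. By the Ascoli--Arzel\`a theorem, the compactness hypothesis of Theorem \ref{thm:abstract} holds for all $b>a$.

\emph{Step 2: categories.} Fix an integer $p>2cT/\delta_a$. On the relatively open set where $\min|r|>\delta_a$, the loop $r$ is linearly homotopic in $\mathcal M$ to the polygonal loop with vertices $r(jT/p)$, $j=1,\dots,p$. The polygonal loops in $\mathcal M$ with these nodes form an open subset of $\RR^{3p}$. Each component of this set is covered by $3p+1$ open sets contractible in it. As $\mathcal M$ is connected, we get $\cat_f(\Phi^a)\le3p+1$.

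By a theorem of Fadell and Husseini \cite{FaHu89,FaHu92}, $\mathcal M$ contains compact sets of arbitrarily large category in $\mathcal M$. Let $\mathcal C$ be one of category at least $3p+2$. Convolve its loops with a fixed narrow smooth kernel, and then multiply them by a small positive constant. This gives a map $r\mapsto\hat r$, homotopic in $\mathcal M$ to the inclusion of $\mathcal C$, such that $(\hat r,0)\in D$ for all admissible parameters. By \eqref{eq:bounds} there is $b>a$, independent of the parameters, with $I(\hat r,0)\le b$ on $\mathcal C$. Pulling back coverings through this map, we find $\cat_f(\Phi^b)\ge3p+2$.

Theorem \ref{thm:abstract} now provides $x\in D$ such that $a\le I(x)\le b$ and
\begin{equation}\label{eq:inequality}
dI(x)[u-x]\ge0,\qquad\forall\ u\in K.
\end{equation}

\emph{Step 3: removal of the constraints.} Let $\mathsf F_i(t)$ be the total force on the $i$-th particle along $x$, including the external one. Adding a constant to $x_i$ preserves $K$, so \eqref{eq:inequality} and Lemma \ref{lem:action} give $\int_0^T\mathsf F_i=0$.

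Among the primitives $\Pi_i$ of $\mathsf F_i$, choose one which minimizes $\int_0^T(m_i^2c^2+|\Pi_i|^2)^{1/2}dt$. Then
\[
p_i^{-1}(\Pi_i)=\frac{c\,\Pi_i}{\sqrt{m_i^2c^2+|\Pi_i|^2}}
\]
has zero mean, so it is the derivative of a $T$-periodic function $u_i$. We must have $|\Pi_i(0)|\le T\|\mathsf F_i\|_\infty$, since otherwise $\Pi_i(0)\cdot\dot u_i$ would be positive everywhere. Therefore $\frac{d}{dt}p_i(\dot u_i)=\mathsf F_i$ and, with an absolute constant $C$,
\begin{equation}\label{eq:frozen}
\begin{gathered}
\|p_i(\dot u_i)\|_\infty\le2T\|\mathsf F_i\|_\infty,\qquad\|\ddot u_i\|_\infty\le\frac{\|\mathsf F_i\|_\infty}{m_i},\\
\Lip\ddot u_i\le\frac{\Lip\mathsf F_i}{m_i}+\frac{C\|\mathsf F_i\|_\infty^2}{m_i^2c}.
\end{gathered}
\end{equation}

We choose the parameters so that $u=(u_1,u_2)\in K$. We use \eqref{eq:geometry}, \eqref{eq:force} and the bound $|z|\ge\delta_b/2$.
\begin{itemize}
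\item Since $|\dot x_1|\le c$, $|\dot x_2|\le c/2$ and $|\ddot x_2|\le1$, the norm $\|\mathsf F_1\|_\infty$ is bounded independently of the parameters. By \eqref{eq:frozen} we can fix $L_1<c$ and $L_2$ which bound $\dot u_1$ and $\ddot u_1$.
\item For the delays in $\mathsf F_1$ we have $0<\dot s\le4$, and $\Lip\ddot x_2\le1$. So $\Lip\mathsf F_1$ has a bound which depends on $L_2$, but not on $L_3$ or $m_2$. By \eqref{eq:frozen} we can fix $L_3$ which bounds $\Lip\ddot u_1$.
\item With $L_1,L_2,L_3$ fixed, $\|\mathsf F_2\|_\infty+\Lip\mathsf F_2$ is bounded independently of $m_2$. By \eqref{eq:frozen}, the quantities $\|\dot u_2\|_\infty$, $\|\ddot u_2\|_\infty$ and $\Lip\ddot u_2$ are $O(1/m_2)$. For $m_2$ large they are below $m_2^{-1/2}$.
\end{itemize}
Thus $u$ is admissible in \eqref{eq:inequality}, and an integration by parts gives
\[
0\le dI(x)[u-x]=-\sum_{i=1}^2\int_0^T\big(p_i(\dot u_i)-p_i(\dot x_i)\big)\cdot(\dot u_i-\dot x_i)\,dt.
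\]
The maps $p_i$ are strictly monotone, so $\dot x=\dot u$. Hence $\frac{d}{dt}p_i(\dot x_i)=\mathsf F_i$, which is \eqref{eq:WF}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AmCZ89} A. Ambrosetti and V. Coti Zelati, \emph{Perturbation of Hamiltonian systems with Keplerian potentials}, Math. Z. 201 (1989), 227--242.

\bibitem{ArBeTo19} D. Arcoya, C. Bereanu and P.J. Torres, \emph{Critical point theory for the Lorentz force equation}, Arch. Ration. Mech. Anal. 232 (2019), 1685--1724.

\bibitem{BaDeDu13} G. Bauer, D.-A. Deckert and D. D\"urr, \emph{On the existence of dynamics in Wheeler--Feynman electromagnetism}, Z. Angew. Math. Phys. 64 (2013), 1087--1124.

\bibitem{BaDeDuHi} G. Bauer, D.-A. Deckert, D. D\"urr and G. Hinrichs, \emph{Global solutions to the electrodynamic two-body problem on a straight line}, arXiv:1603.05115.

\bibitem{BoDaPa} A. Boscaggin, W. Dambrosio and D. Papini, \emph{Infinitely many periodic solutions to a Lorentz force equation with singular electromagnetic potential}, arXiv:2302.06189.

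\bibitem{BrMa10} H. Brezis and J. Mawhin, \emph{Periodic solutions of the forced relativistic pendulum}, Differential Integral Equations 23 (2010), 801--810.

\bibitem{BrCe72} R.A. Broucke and P.J. Cefola, \emph{On the equinoctial orbit elements}, Celestial Mech. 5 (1972), 303--310.

\bibitem{Ch81} K.-C. Chang, \emph{Variational methods for non-differentiable functionals and their applications to partial differential equations}, J. Math. Anal. Appl. 80 (1981), 102--129.

\bibitem{Cl90} F.H. Clarke, \emph{Optimization and nonsmooth analysis}, SIAM, Philadelphia, 1990.

\bibitem{Cr67} M.G. Crandall, \emph{Two families of periodic solutions of the plane four-body problem}, Amer. J. Math. 89 (1967), 275--318.

\bibitem{DeDuVo} D.-A. Deckert, D. D\"urr and N. Vona, \emph{Delay equations of the Wheeler--Feynman type}, arXiv:1212.6285.

\bibitem{DL09} J. De Luca, \emph{Variational principle for the Wheeler--Feynman electrodynamics}, arXiv:0901.1077.

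\bibitem{DL16} J. De Luca, \emph{Equations of motion for variational electrodynamics}, arXiv:1402.0802.

\bibitem{Dr79} R.D. Driver, \emph{Can the future influence the present?}, Phys. Rev. D 19 (1979), 1098--1107.

\bibitem{FaHu89} E. Fadell and S. Husseini, \emph{A note on the category of the free loop space}, Proc. Amer. Math. Soc. 107 (1989), 527--536.

\bibitem{FaHu92} E. Fadell and S. Husseini, \emph{Infinite cup length in free loop spaces with an application to a problem of the $N$-body type}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 9 (1992), 305--319.

\bibitem{Fo29} A.D. Fokker, \emph{Ein invarianter Variationssatz f\"ur die Bewegung mehrerer elektrischer Massenteilchen}, Z. Phys. 58 (1929), 386--393.

\bibitem{Ja75} J.D. Jackson, \emph{Classical electrodynamics}, second edition, Wiley, New York, 1975.

\bibitem{Kh26} M. Khalaf, D.A. Kosower, D. O'Connell, O. Telem and S. Yan, \emph{From A to B: amplitudes for bound observables}, arXiv:2611.37852.

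\bibitem{Me81} K.R. Meyer, \emph{Periodic solutions of the $N$-body problem}, J. Differential Equations 39 (1981), 2--38.

\bibitem{Mo20} A. Moameni, \emph{Critical point theory on convex subsets with applications in differential equations and analysis}, J. Math. Pures Appl. 141 (2020), 266--315.

\bibitem{Sc63} A. Schild, \emph{Electromagnetic two-body problem}, Phys. Rev. 131 (1963), 2762--2766.

\bibitem{Sz86} A. Szulkin, \emph{Minimax principles for lower semicontinuous functions and applications to nonlinear boundary value problems}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 3 (1986), 77--109.

\bibitem{We78} A. Weinstein, \emph{Bifurcations and Hamilton's principle}, Math. Z. 159 (1978), 235--248.

\bibitem{WhFe49} J.A. Wheeler and R.P. Feynman, \emph{Classical electrodynamics in terms of direct interparticle action}, Rev. Modern Phys. 21 (1949), 425--433.

\bibitem{YaGiLl} J. Yang, J. Gimeno and R. de la Llave, \emph{Persistence and smooth dependence on parameters of periodic orbits in functional differential equations close to an ODE or an evolutionary PDE}, arXiv:2103.05203.

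\end{thebibliography}

\end{document}
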